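# The smoothed growth factor of complete pivoting

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gaussian elimination with complete pivoting is a greedy selection procedure. We study it by slicing its selection events, as Loftus and Taylor (2014) did for forward stepwise regression. For an arbitrary $n\times n$ matrix perturbed by Gaussian noise of inverse polynomial size, we show that the growth factor is $n^{O(\log\log n)}$ with high probability. This improves on the worst-case bound $n^{O(\log n)}$. We also construct a ball of inverse polynomial radius in which every matrix has growth factor $n^{\Omega(\log\log n)}$. The smoothed growth factor of complete pivoting is therefore $n^{\Theta(\log\log n)}$, and in particular it is not polynomial. In the construction the slices are so short that the selected pivots measure the noise and then cancel it.

## 1. Introduction

Consider solving a linear system by Gaussian elimination. Error bounds for the computed solution depend on the *growth factor*, the ratio of the largest entry seen during elimination to the largest entry of the input. Complete pivoting tries to keep this ratio small by choosing the largest remaining entry as the pivot in each step. Even so, its worst-case growth factor is $n^{\Theta(\log n)}$ (Wilkinson, 1961; Shah and Urschel, 2026).

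One may hope that bad examples disappear under a little noise. Sankar, Spielman and Teng (2006) proved this for elimination *without* pivoting: after a Gaussian perturbation of size $\sigma$, the growth factor is polynomial in $n$ and $1/\sigma$ with high probability. They raised the problem of extending the analysis to partial and complete pivoting; see also Edelman and Urschel (2024). The obstacle is that pivots are chosen using the noise, so the chosen submatrix is no longer Gaussian.

The same obstacle arises in inference after model selection. Loftus and Taylor (2014) write the event that a greedy procedure makes a given choice as a list of quadratic inequalities. They hold most of the data fixed and slice through this event. The remaining data then have their original law, truncated to the slice.

The present work uses this idea twice to settle the problem for complete pivoting. Control of the truncated law gives an upper bound. Arranging for the slices to be very short gives a matching lower bound.

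As a small example of the second use, consider a matrix with rows $(1-\theta^2/2,\ \theta)$, where $\theta$ runs over a grid. Suppose an error adds $e$ times the second column to the first. The first column becomes $1+e^2/2-(\theta-e)^2/2$, so the pivot is in the row whose $\theta$ is nearest to $e$.

| $\theta$ | $-0.2$ | $-0.1$ | $0$ | $0.1$ | $0.2$ |
|---|---|---|---|---|---|
| first column | 0.964 | 0.987 | 1.000 | **1.003** | 0.996 |

*Table 1. The case $e=0.08$. The event that $\theta=0.1$ is selected has slice $0.05\le e\le 0.15$.*

The selected row carries an estimate of $e$ in its second entry, and elimination passes this estimate to the other rows. A matrix fixed in advance can thus respond to its own perturbation.

Section 2 sets up notation, reviews earlier work and states the two theorems. Section 3 proves the upper bound and Section 4 the lower bound. Section 5 combines them. One auxiliary random matrix is constructed in Appendix A.

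## 2. Gaussian elimination with complete pivoting

### 2.1 Background and notation

All matrices are real and all arithmetic is exact. We write $|A|_\infty$ for the largest absolute entry, $\|A\|$ for the spectral norm, $s_{\min}(A)$ for the least singular value, and $A_{I,J}$ for a submatrix. The $e_i$ are coordinate *row* vectors. The letters $c,C$ denote positive absolute constants.

A square matrix with nonzero leading minors factors as $X=LU=LDV$, with $L$ unit lower triangular, $D$ diagonal and $V$ unit upper triangular. The entries of $D$ are the pivots. Put
$$\kappa(X)=\max\{\|L^{-1}\|,\|V^{-1}\|\}.$$
If $X$ is split into blocks, with $Y=X_{21}X_{11}^{-1}$ and $Z=X_{11}^{-1}X_{12}$, then
$$L^{-1}=\begin{pmatrix}L_{11}^{-1}&0\\-L_{22}^{-1}Y&L_{22}^{-1}\end{pmatrix},\qquad V^{-1}=\begin{pmatrix}V_{11}^{-1}&-ZV_{22}^{-1}\\0&V_{22}^{-1}\end{pmatrix}.\tag{1}$$
Here $L_{22}$ and $V_{22}$ are the factors of the Schur complement of $X_{11}$.

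### 2.2 Description of the algorithm

> **Algorithm 1 (complete pivoting).** Set $A^{(0)}=A$. For $t=1,2,\dots$, while $A^{(t-1)}$ has a nonzero entry:
>
> 1. Choose $(i_t,j_t)$ maximizing $|A^{(t-1)}_{ij}|$.
> 2. Delete row $i_t$ and column $j_t$, and set $A^{(t)}_{ij}=A^{(t-1)}_{ij}-A^{(t-1)}_{ij_t}A^{(t-1)}_{i_tj}/A^{(t-1)}_{i_tj_t}$.

We call $A^{(t)}$ the *residual*. The growth factor is
$$\rho(A)=\max_t|A^{(t)}|_\infty/|A|_\infty.$$
A nonsingular matrix is *ordered* if $(1,1),(2,2),\dots$ is a valid sequence of choices, with ties allowed, and all its pivots are positive. Residuals of an ordered matrix refer to this sequence.

### 2.3 Performance of complete pivoting

Wilkinson (1961) proved that $\rho(A)\le n^{O(\log n)}$, and Bisain, Edelman and Urschel (2025) improved the constant in the exponent. Shah and Urschel (2026) showed that quasi-polynomial growth occurs. For an arbitrary matrix with noise added, we know of no earlier upper bound below the worst-case one, and of no superpolynomial lower bound at inverse polynomial noise.

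More is known for partial pivoting. Sankar (2004) proved the smoothed bound $(n/\sigma)^{O(\log n)}$. Huang and Tikhomirov (2024) proved polynomial growth for centered Gaussian matrices. Urschel (2026) found the exponent $1/2$ in that case and improved the smoothed bound to $n^{O(1)}\sigma^{-O(\log\log n)}$.

Our results are as follows. Throughout, $\Gamma$ is an $n\times n$ matrix of independent standard Gaussians.

**Theorem 1.** *Let $n\ge3$, $\|\bar A\|\le1$ and $\sigma,\alpha\in(0,1]$. With probability at least $1-\alpha$,*
$$\rho(\bar A+\sigma\Gamma)\le\big(n/(\sigma\alpha)\big)^{C\log\log n}.$$

**Theorem 2.** *For every sufficiently small $\varepsilon>0$ and every $n\ge1/\varepsilon$ there is an $n\times n$ matrix $\bar A$ with $\|\bar A\|\le1$ such that*
$$\rho(A)\ge(1/\varepsilon)^{c\log\log(1/\varepsilon)}\qquad\text{whenever }|A-\bar A|_\infty\le\varepsilon .$$
*This holds however ties are broken.*

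## 3. Upper bounds after pivot selection

### 3.1 Background

Let $A=\bar A+\sigma\Gamma$, and let $A_k$ be its submatrix on the first $k$ pivot rows and columns. Almost surely all minors of $A$ are nonzero and there are no ties. The Schur complement formula and $|A|_\infty\ge\|A\|/n$ give
$$\rho(A)\le n\big(1+\|A\|\max_k\|A_k^{-1}\|\big).\tag{2}$$

We count the small singular values of $A_k$ over shorter and shorter blocks of steps, taking a union bound over the pivots in each block. This scheme comes from Huang and Tikhomirov (2024) and Urschel (2026). They use the fact that partial pivoting has not yet looked at later columns. Complete pivoting looks at every entry in its first step, so we need a substitute.

### 3.2 Quadratic framework and derivation of the bound

Let $s=((i_1,j_1),\dots,(i_k,j_k))$ be a possible outcome of the first $k$ steps. With residuals computed along $s$, its selection event is
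$$E_s=\bigcap_{t\le k}\ \bigcap_{i,j}\Big\{\big(A^{(t-1)}_{ij}\big)^2\le\big(A^{(t-1)}_{i_tj_t}\big)^2\Big\}.$$

Fix a set $I'$ of $m$ rows and a set $J'$ of $m$ columns, and consider outcomes $s$ that avoid both. Let $A^\circ$ be $A$ with these rows and columns deleted, and let $y$ list the deleted entries. The inequalities with $i\notin I'$ and $j\notin J'$ involve only $A^\circ$. They form the event $E_s^\circ$ that Algorithm 1 selects $s$ when run on $A^\circ$. The other inequalities confine $y$ to a slice $\mathcal S_s(A^\circ)$.

Given $E_s$ and $A^\circ$, the vector $y$ is therefore Gaussian truncated to this slice. For any event $\mathcal B_s$,
$$\mathbb P(E_s\cap\mathcal B_s)=\mathbb E\big[1_{E_s^\circ}\,\mathbb P(y\in\mathcal S_s(A^\circ),\ \mathcal B_s\mid A^\circ)\big].$$
Dropping the truncation increases the right side. The events $E_s^\circ$ are almost surely disjoint, so summing over $s$ costs nothing. We have proved the following.

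**Lemma 3.** *If $\mathbb P(\mathcal B_s\mid A^\circ)\le\beta$ for every $s$ avoiding $I'$ and $J'$, then $\sum_s\mathbb P(E_s\cap\mathcal B_s)\le\beta$, the sum being over those $s$.*

Let $\nu(B,\tau)$ count the singular values of $B$ below $\tau$, with value $0$ for the empty matrix. Put
$$M=2n/\alpha,\qquad\delta=(\sigma/M)^{30},\qquad\varphi=\delta/(3M).$$

**Lemma 4.** *For $k\ge0$, $1\le m\le n-k$ and $0<\tau\le1$,*
$$\mathbb P\big(\|A\|\le M,\ \ \nu(A_k,\tau)\le m/2,\ \ \nu(A_{k+m},\varphi^2\tau)\ge\sqrt m/2\big)\le\alpha/(2n^2).$$

**Proof:** Fix $I',J'$ and an outcome $s$ avoiding them, with rows $I$ and columns $J$. Let $\mathcal B_s$ be the displayed event with $A_k$ replaced by $A_{I,J}$ and $A_{k+m}$ replaced by $(F\ \ F')$, where
$$F=A_{I\cup I',J},\qquad F'=A_{I\cup I',J'}.$$
Condition on $A^\circ$, and suppose $p=\nu(A_{I,J},\tau)\le m/2$.

*The new rows.* Let the columns of $W$ be the right singular vectors of $A_{I,J}$ for these $p$ values. Then $N=A_{I',J}W$ has independent Gaussian entries of variance $\sigma^2$. For a fixed unit vector $x$ we have $\mathbb P(\|Nx\|\le2\delta)\le(2\delta/\sigma)^m$. A $\delta/M$-net of the sphere with at most $(3M/\delta)^p$ points gives
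$$\mathbb P\big(\|N\|\le M,\ s_{\min}(N)<\delta\big)\le(12M\delta/\sigma^2)^{m/2}.$$

Suppose this event fails and $\|A\|\le M$. Write $x=x_1+x_2$, with $x_1$ in the range of $W$ and $x_2$ orthogonal to it. Then $\|Fx\|\ge\tau\|x_2\|$ and $\|Fx\|\ge\delta\|x_1\|-M\|x_2\|$. Together these give $\|Fx\|\ge\varphi\tau\|x\|$. This conclusion is immediate when $p=0$.

*The new columns.* Condition also on $F$. Let the columns of $Q$ be an orthonormal basis for the orthogonal complement of its range. The $m\times m$ matrix $N'=Q^TF'$ has independent Gaussian entries of variance $\sigma^2$. Put $p'=\lceil\sqrt m/2\rceil$. We use a simple form of the overcrowding estimate of Nguyen (2018).

If $\nu(N',\delta)\ge p'$, then $\|N'x\|\le\delta\|x\|$ on a subspace of dimension $p'$. In a basis matrix of that subspace, choose the set $S$ of $p'$ rows with the largest absolute determinant. Cramer's rule gives another basis that restricts to the identity on $S$ and has entries bounded by $1$. Hence each column of $N'$ in $S$ is within $\delta\sqrt m$ of the span of the columns outside $S$. That span has codimension at least $p'$, so
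$$\mathbb P\big(\nu(N',\delta)\ge p'\big)\le m^{p'}(\delta\sqrt m/\sigma)^{p'^2}\le(n^2\delta/\sigma)^{m/4}.$$

Otherwise $\|N'x'\|\ge\delta\|x'\|$ on a subspace of codimension at most $p'-1$. For $x'$ in this subspace and $w=Fx+F'x'$,
$$\|x'\|\le\|w\|/\delta,\qquad\|x\|\le(\|w\|+M\|x'\|)/(\varphi\tau).$$
Thus $\|w\|\ge\varphi^2\tau\|(x,x')\|$. It follows that $\nu((F\ \ F'),\varphi^2\tau)\le p'-1<\sqrt m/2$, so $\mathcal B_s$ fails.

Apply Lemma 3, and sum over the at most $n^{2m}$ choices of the rows $I'$ and columns $J'$ used in steps $k+1,\dots,k+m$. The total is at most
$$(12n^4M\delta/\sigma^2)^{m/2}+(n^{10}\delta/\sigma)^{m/4}\le2M^{-5}\le\alpha/(2n^2).\qquad\square$$

### 3.3 Proof of Theorem 1

Since $\mathbb E\|A\|_F^2\le2n^2$, we have $\|A\|\le M$ with probability at least $1-\alpha/2$.

Fix $k\le n$. Subtract $2,4,16,256,\dots$ from $k$ for as long as the remainder stays positive. Reading backwards from the remainder, we obtain
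$$k=m_1+\dots+m_b,\qquad m_i\le m_{i+1}^2,\qquad m_b\le2,\qquad b\le2+\log_2\log_2n.$$
Apply Lemma 4 to block $i$ with $\tau=\varphi^{2(i-1)}$. Outside the exceptional events, induction gives
$$\nu(A_{m_1+\dots+m_i},\varphi^{2i})<\sqrt{m_i}/2.$$
For $i<b$ the right side is at most $m_{i+1}/2$, as the next block requires. For $i=b$ it is less than $1$, so $\|A_k^{-1}\|\le\varphi^{-2b}$. Over all $k$ we have used Lemma 4 at most $n^2$ times. The theorem follows from (2). $\square$

## 4. Lower bounds from short slices

### 4.1 Summary and parameters

We begin with an outline. We track residuals of the form $(X+\Xi)\Phi$, where $X$ is the intended matrix, $\Xi$ holds errors of individual rows, and $\Phi\approx I$ is an error shared by all rows. One *cycle* of the construction multiplies the residual by about $T$. If its triangular factors have inverses of norm about $T$, the individual errors keep roughly their relative size. The shared error, left alone, would grow by a factor of about $T$. We measure it as in Table 1 and cancel it.

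To preserve $r$ columns we must cancel $r^2$ numbers, and each pivot measures one number. A cycle therefore uses roughly $r^2$ columns, which leaves room for order $\log\log n$ cycles. This mirrors the square root in Lemma 4.

Let $\ell$ be a sufficiently large integer. Set
$$g=2^\ell,\qquad T=g^\ell=2^{\ell^2}.$$
Let $d$ be the power of two in $[256\ell g,512\ell g)$, and put $q=d^6$. The letter $K$ denotes a quantity bounded by $2^{C\ell^{3/2}}$, which may change from line to line. In particular $K=T^{o(1)}$.

### 4.2 One level of amplification

Columns of an ordered matrix are *separated* if the corresponding columns of its factor $U$ have pairwise disjoint supports.

The existence of quasi-polynomial growth is due to Shah and Urschel (2026). We need examples that also have separated columns and $\kappa$ comparable to the growth, so we build them directly. The first ingredient is proved in Appendix A.

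**Lemma 5.** *For every $p\ge q$ there is an ordered $2p\times2p$ matrix $W$ with pivots in $[1,d]$ and*
$$|W|_\infty=1,\qquad W^{(p)}=dI_p,\qquad\|W\|\le d^2,\qquad\kappa(W)\le6p.$$

**Lemma 6.** *Let $X$ be an ordered $R\times R$ matrix with $|X|_\infty\le1$ and $\|X\|\le8d^2$. Suppose $w$ marked columns are separated, and $4R+3q(w+1)\le T$. There is an ordered matrix $X^+$ of size $R^+\le4R+3q(w+1)$ such that:*

*(a) $|X^+|_\infty\le1$ and $\|X^+\|\le8d^2$;*

*(b) its first $R^+-R$ pivots lie in $[1,d]$ and leave the residual $gX$;*

*(c) $\kappa(X^+)\le4R^++2d\,\kappa(X)$;*

*(d) the marked columns are separated in $X^+$.*

**Proof:** Split the columns of $X$ into groups. Each marked column is a group by itself, and the others form at most $R/q+1$ groups of size at most $q$. Give each group $q$ new coordinates, for a total of $p\le R+q(w+1)$.

Let $H$ be the symmetric orthogonal Sylvester–Hadamard matrix of order $d^2$, whose entries are $\pm1/d$. Define $p\times p$ matrices $H_1,H_2,H_3$ that act within each group as $H\otimes I\otimes I$, $I\otimes H\otimes I$ and $I\otimes I\otimes H$. Put
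$$Q=\begin{pmatrix}I&H_2\\ \frac14(H_1-I)H_2&\frac14H_1\end{pmatrix}.$$
Let $Q_t$ be its residual after $t$ diagonal pivots, padded with zeros to size $2p$.

For $t\le p$, the only surviving entries that have changed are in the lower right block. That block equals
$$\tfrac14H_1-\tfrac14(H_1-I)H_2\Pi_tH_2,$$
where $\Pi_t$ projects onto the first $t$ coordinates. Its norm is at most $3/4$, and it equals $I/4$ at $t=p$. So $Q$ is ordered, with pivots $1$ and $1/4$, and $\|Q_t\|\le4$ for all $t$.

*Attaching $X$.* Let $\Sigma$ be a $p\times R$ matrix with one nonzero entry $\epsilon_j=\pm1$ in each column $j$. Place these entries in distinct rows, each among the coordinates of its column's group. Define
$$Z=\begin{pmatrix}0\\ dH_3\Sigma\end{pmatrix},\qquad Y=-\frac{4g}{d^2}\begin{pmatrix}0&X\Sigma^TH_3H_1\end{pmatrix},\qquad M_t=\begin{pmatrix}dQ_t&dQ_tZ\\ dYQ_t&gX+dYQ_tZ\end{pmatrix}.$$
Then $\|Z\|=d$, $\|Y\|\le32g$ and $dYQZ=-gX$. Eliminating the first $t\le2p$ diagonal pivots of $M_0$ gives $M_t$, with zero padding.

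Each entry of $dYQ_t$ has the form $\sum_jX_{ij}\epsilon_jz_j$, where $z$ does not depend on the signs and $\|z\|\le16g/d$. Up to sign, each entry of $dYQ_tZ$ has the same form with $\|z\|\le16g$. For independent random signs, Hoeffding's inequality bounds such a sum by $3\ell\|z\|$, except with probability $2e^{-9\ell^2/2}$. There are at most $T^3$ sums. We can therefore fix signs for which, for all $t$,
$$|dYQ_t|_\infty\le1,\qquad|gX+dYQ_tZ|_\infty\le g+48\ell g\le d/4.$$

The matrix $Q_t$ only couples coordinates with the same group and the same third tensor index. Hence every nonzero entry of $Q_tZ$ is, up to sign, an entry of the second block column of $Q_t$. It follows that $M_0$ is ordered, and its first $2p$ pivots leave $gX$.

Let $M'$ be $M_0$ with its leading block $dI_p$ replaced by zero. The same bounds, together with $dYQZ=-gX$, give
$$|M'|_\infty\le1,\qquad\|M'\|\le2d+4d^2+128gd\le7d^2.$$

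*Supplying the diagonal.* Add $p$ coordinates in front, take $W$ from Lemma 5, and set
$$X^+=(W\oplus0_{p+R})+(0_p\oplus M').$$
The two terms have disjoint supports. The first $p$ steps change only the part coming from $W$. Their pivots are at least $1$, and they leave $M_0$. So $X^+$ is ordered, has size $R+3p$, and satisfies (a) and (b).

Split $X^+$ after $3p$ coordinates. The triangular factors of its leading block are products of those of $W$ and $Q$, so that block has $\kappa\le12p$. Because $Y$ and $Z$ vanish on their first $p$ coordinates,
$$X^+_{21}=(0\ \ Y)X^+_{11},\qquad X^+_{12}=X^+_{11}\begin{pmatrix}0\\Z\end{pmatrix}.$$
Now (1) gives (c). Finally, in a column inherited from $X$, the new rows of $U$ are nonzero only at coordinates of that column's group. This gives (d). $\square$

### 4.3 An amplifier with check columns

**Lemma 7.** *Let $1\le r\le2^{\ell^{3/2}}$. There is an ordered matrix $G=LU$ of size $R=m+r\le g^{10}r^2$ with the following properties. Put $\gamma=1/(4R)$, $\tau=T/4$ and $u_t=U_{tt}$, and call the last $r$ indices data indices.*

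*(a) $|G|_\infty\le1$ and $G^{(m)}=\tau I_r$. For $t\le m$ we have $1/4\le u_t\le T^2$, and all other entries of $G^{(t-1)}$ have absolute value at most $(1-\gamma)u_t$.*

*(b) $\kappa(G)\le KT$.*

*(c) For each pair $(a,b)$ of data indices there are indices $i_{ab},k_{ab}\le m$ and a set $J_{ab}\subset\{1,\dots,k_{ab}-1\}$. All the sets $J_{ab}$ and $\{k_{ab}\}$ are pairwise disjoint. For $j\le m$, the number*
$$U_{j,i_{ab}}-\gamma U_{jb}$$
*vanishes unless $j\in J_{ab}$. For $j\in J_{ab}$ we denote it by $\omega_j$, and $|\omega_j|\le T^2$.*

*(d) Split $G$ after $m$ coordinates and put $Y=G_{21}G_{11}^{-1}$. Column $k_{ab}$ of $Y$ has a single nonzero entry, $\mu_{ab}\in[1/(2r),1]$, in row $a$.*

**Proof:** Start with $2r^2+r$ indices: first the $i_{ab}$, then the $k_{ab}$, then the data indices. Let
$$X_0=I+r^{-1}\sum_{a,b}e_a^Te_{k_{ab}}.$$
This matrix is ordered, its factor $U$ is the identity, and $\|X_0\|,\kappa(X_0)\le2$. Mark the columns $i_{ab}$ and apply Lemma 6 a total of $\ell$ times. The result $X_\ell$ has trailing residual $TX_0$, pivots in $[1,T^2]$, and
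$$R\le4^\ell\big(3r^2+q(r^2+1)\big)\le g^{10}r^2,\qquad\kappa(X_\ell)\le(2d)^\ell(2+4\ell R)\le KT.$$
The bound on $R$ also verifies the size hypothesis of Lemma 6 at each application.

Next we remove ties by diagonal scaling, in the manner of Edelman and Urschel (2024). Let $\Delta$ be diagonal, with entries $1-2\gamma j$ for $j\le m$ and $1/2$ afterwards. Put $\tilde G=\Delta X_\ell\Delta$. In each of its first $m$ steps, every other entry is at most $1-2\gamma$ times the pivot in absolute value. Let $J_{ab}$ be the support of column $i_{ab}$ of its upper factor $\tilde U$. These sets are disjoint and precede every index $k_{a'b'}$.

To obtain $G$, add $\gamma$ times column $b$ to column $i_{ab}$, for every pair $(a,b)$. This operation commutes with the steps that precede the trailing block of size $2r^2+r$. That block stays lower triangular with the same diagonal, and its off-diagonal entries all lie in data rows and non-data columns.

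Thus the pivots are unchanged, and each residual entry changes by at most $\gamma$ times the current pivot. This proves (a). For $j\le m$ we have $U_{j,i_{ab}}-\gamma U_{jb}=\tilde U_{j,i_{ab}}$, which proves (c). Formula (1), applied at the trailing block, shows that the scaling and the column operations change $\kappa$ by a bounded factor. This proves (b).

Finally, column $k=k_{ab}$ of $L$ has one off-diagonal entry, namely $r^{-1}\Delta_{aa}/\Delta_{kk}$ in row $a$. Since $Y=L_{21}L_{11}^{-1}$, this proves (d). $\square$

### 4.4 Measuring and cancelling the noise

Let $\eta=T^{-C_0}$. We write $O_*(x)$ for a quantity of norm at most $T^Cx$, where $C$ does not depend on $C_0$. We choose the absolute constant $C_0$ last, so that each of these finitely many factors $T^C$ is much smaller than $\eta^{-1/6}$.

Say that $A$ is an *$h$-copy of $X$ at scale $\lambda>0$* if, up to the order of its rows,
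$$A=\lambda\left(\begin{pmatrix}X+\Xi\\ \Omega\end{pmatrix}\Phi\quad\ \Psi\right),$$
where
$$|\Phi-I|_\infty\le h\eta,\qquad|\Xi|_\infty\le h\eta^4,\qquad|\Omega|_\infty,\ |\Psi|_\infty\le h\eta^{1/2}.$$
There may be any number of extra rows $\Omega$ and extra columns $\Psi$.

**Lemma 8.** *Let $X'$ have $n'$ rows and $r\le2^{\ell^{3/2}}$ columns, with $|X'|_\infty\le2$. There is a matrix $X$ with $R\le g^{10}r^2$ columns, at most $n'+R\eta^{-2}$ rows, and $|X|_\infty\le2$, such that the following holds. For $1\le h\le T$, Algorithm 1 takes any $h$-copy of $X$ at scale $\lambda$, in $R-r$ steps, to a $Kh$-copy of $X'$ at scale $\lambda T/(8r)$.*

**Proof:** Take $G$ from Lemma 7. Let $x_1,\dots,x_m$ be its first $m$ rows, forming a matrix $P$, and let $B$ consist of its last $r$ rows. Then
$$B=YP+\tau(0\ \ I_r).\tag{3}$$

After $t$ steps of elimination with the rows of $P$, a row $x$ has residual $xF_t$. Here $F_t$ is an $R\times(R-t)$ matrix whose bottom block is the identity. By (1), the first column of $F_{t-1}$ is $u_t$ times column $t$ of $U^{-1}$, and $F_m$ is $\tau$ times the last $r$ columns of $U^{-1}$. Lemma 7(b) gives
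$$\|U^{-1}\|,\ \|F_m\|,\ \|Y\|\le KT.\tag{4}$$
It also shows that every leading principal submatrix of $G$ has an inverse of norm at most $T^3$.

*The construction.* Put $\zeta=T^{-5}$. For each pair $(a,b)$, with $k=k_{ab}$, define
$$v_j=\zeta e_a+\zeta^2e_k\quad(j\in J_{ab}),\qquad v_k=\zeta e_b-\frac{\tau u_k}{\mu_{ab}\gamma\zeta^4}\sum_{j\in J_{ab}}\omega_jx_j.$$
Set $v_j=0$ for all other $j\le m$. All these vectors are $O_*(1)$. Steps in $J_{ab}$ will measure the error, and step $k_{ab}$ will correct entry $(a,b)$.

For each $j\le m$, *bundle* $j$ consists of the rows
$$(1-\theta^2/2)x_j+\theta v_j,\qquad\theta\in\eta^2\mathbb Z,\quad|\theta|\le\eta^{2/3}.$$
The matrix $X$ consists of all the bundles and the rows of $X'B/(2r)$. It satisfies the stated bounds on size and entries.

Now take an $h$-copy of $X$. We may assume $\lambda=1$. Put $E=\Phi-I$ and $N=EU^{-1}$, so that $|N|_\infty\le T^2h\eta$. Define, for $j\in J_{ab}$ and $k=k_{ab}$,
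$$\theta_j^*=\zeta N_{aj}+\zeta^2N_{kj},\qquad\theta_k^*=\zeta N_{bk}+\frac{\tau}{\mu_{ab}\gamma\zeta^2}\sum_{j\in J_{ab}}\omega_j\theta_j^*.\tag{5}$$
Put $\theta_t^*=0$ for the other indices. Then $|\theta_t^*|\le T^{12}\eta$ for every $t$.

*The selected pivots.* We claim that step $t\le m$ selects column $t$ and a row of bundle $t$, with parameter
$$\theta_t=\theta_t^*+O_*(\eta^2).\tag{6}$$
Assume this for the earlier steps, so that $|\theta_j|\le T^{13}\eta$ for $j<t$. In the first $R$ columns, the selected rows are then $x_j+O_*(\eta)$. By the bound on leading inverses, the actual elimination map is
$$\hat F_{t-1}=F_{t-1}+O_*(\eta),$$
and its bottom block is exactly the identity.

Give each row a nominal value: $x_j$ in bundle $j$, the corresponding row of $X'B/(2r)$ for the other rows of $X$, and zero for an extra row. Nominal entries in extra columns are zero. Every entry of the current residual is within $O_*(\eta^{1/2})$ of the nominal residual.

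In the nominal residual, bundle $t$ has the entry $u_t$ in column $t$. All other entries have absolute value at most $(1-\gamma)u_t$. This uses Lemma 7(a) and the fact that each row of $X'/(2r)$ has absolute sum at most $1$. Since $\gamma u_t\ge1/(16R)$, the pivot is in column $t$ and bundle $t$.

To find its parameter, let $f(x)$ be the first entry of $x\Phi\hat F_{t-1}$, normalized so that $f(x_t)=1$. This linear functional satisfies
$$f(x)=(xU^{-1})_t+O_*(\eta\|x\|).$$
For $i>t$, the first entry of $e_i\hat F_{t-1}$ is exactly zero, and so
$$f(e_i)=N_{it}+O_*(\eta^2).\tag{7}$$
Also, $f$ vanishes on the rows of $X+\Xi$ already selected. Hence for $j<t$,
$$f(x_j)=-\theta_j(v_jU^{-1})_t+O_*(\eta^2).\tag{8}$$

If $t\in J_{ab}$, then (7) gives $f(v_t)=\theta_t^*+O_*(\eta^2)$. If $t=k_{ab}$, then $(v_jU^{-1})_t=\zeta^2/u_t$ for $j\in J_{ab}$. In that case (7), (8), and (6) for these $j$ give the same conclusion. It is trivial when $v_t=0$.

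Up to a common positive factor, the entries of bundle $t$ in column $t$ are
$$1+\tfrac12f(v_t)^2-\tfrac12\big(\theta-f(v_t)\big)^2+O_*(\eta^4).$$
Some grid point is within $\eta^2$ of $f(v_t)$. Every maximizer is therefore within $O_*(\eta^2)$ of $f(v_t)$, which proves (6).

The implied constant does not increase along the induction. Apart from the fixed bound $|\theta_j|\le T^{13}\eta$, we used (6) only at the steps $k_{ab}$, and there only for $j\in J_{ab}$.

*Cancellation of the shared error.* Let $\mathcal R(x)=x\Phi\hat F_m$. This map vanishes on the selected rows of $X+\Xi$, so $\mathcal R(x_j)=-\theta_j^*v_jF_m+O_*(\eta^2)$. Define $\Phi'=\mathcal R(B)/\tau$. By (3), for data indices $a,b$,
$$(\Phi'-I)_{ab}=\tau N_{ab}-\tau^{-1}\sum_{j\le m}Y_{aj}\theta_j^*(v_jF_m)_b+O_*(\eta^2).\tag{9}$$

The first term is the amplified error. Comparing entries $(a,b)$ and $(a,i_{ab})$ of the identity $NU=E$, and using Lemma 7(c), gives
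$$\tau N_{ab}=\gamma^{-1}\sum_{j\in J_{ab}}\omega_jN_{aj}+E_{ab}-\gamma^{-1}E_{a,i_{ab}}.\tag{10}$$

Now consider the sum in (9). For $j$ in any of the sets $J_{a'b'}$, we have $|\theta_j^*|\le2\zeta T^2h\eta$ and $\|v_jF_m\|\le2\zeta$. By (4), all these terms together contribute at most $h\eta$.

For $k=k_{a'b'}$ we have $v_kF_m=\zeta e_{b'}$, because $PF_m=0$. By Lemma 7(d), only $k=k_{ab}$ contributes to entry $(a,b)$. By (5), the amount it subtracts is
$$\frac{\mu_{ab}\zeta\theta_k^*}{\tau}=\gamma^{-1}\sum_{j\in J_{ab}}\omega_jN_{aj}+\frac\zeta\gamma\sum_{j\in J_{ab}}\omega_jN_{kj}+\frac{\mu_{ab}\zeta^2}{\tau}N_{bk}.$$
The last two terms are each at most $h\eta$ in absolute value. The first cancels the sum in (10). Therefore
$$|\Phi'-I|_\infty\le(4R+5)h\eta\le Kh\eta.$$

*The remaining errors.* Put $\lambda'=\tau/(2r)=T/(8r)$. By (4), the map $x\mapsto\mathcal R(x)\Phi'^{-1}/\lambda'$ has norm at most $K$. If $x'$ is a row of $X'$ and $\xi$ is the corresponding row of $\Xi$, then
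$$\mathcal R\big(x'B/(2r)+\xi\big)=\lambda'(x'+\xi')\Phi',\qquad|\xi'|_\infty\le Kh\eta^4.$$
Likewise the rows of $\Omega$ become extra rows bounded by $Kh\eta^{1/2}$. Unselected bundle rows have residual $O_*(\eta^{2/3})$ in the data columns, so they also qualify as extra rows.

Finally, elimination subtracts from each row a combination of the $m$ selected rows. Its coefficient vector is within $O_*(\eta^{1/2})$ of $x'Y/(2r)$, of $e_j$, or of $0$, according to the type of the row. Its absolute sum is thus at most $KT$. The entries in the extra columns are then at most $KTh\eta^{1/2}$, which becomes $Kh\eta^{1/2}$ after division by $\lambda'$. $\square$

### 4.5 Proof of Theorem 2

Start from the $1\times1$ matrix $(1)$ and apply Lemma 8 a total of $s=\lfloor\frac13\log_2\ell\rfloor$ times. The numbers of columns satisfy $r_0=1$ and $r_{i+1}\le g^{10}r_i^2$. Hence, for $i\le s$,
$$r_i\le g^{10(2^i-1)}\le2^{10\ell^{4/3}}\le2^{\ell^{3/2}},$$
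so each application is allowed. The resulting matrix $X$ has at most $K\eta^{-2}$ rows and $K$ columns, and $\|X\|\le\eta^{-2}$. For $n\ge\eta^{-6}$, pad it with zeros to size $n\times n$.

Any matrix within $\eta^4$ of the padded matrix, entry by entry, is a $1$-copy of $X$ at scale $1$ with $\Phi=I$. Since $K^s\le T$, the parameter $h$ stays at most $T$ through all $s$ cycles. We reach a $T$-copy of $(1)$ at scale at least $(T/K)^s\ge T^{s-1}$. This residual has an entry of at least $T^{s-1}/2$, while the input entries were bounded by $3$. So the growth factor is at least $T^{s-1}/6$.

Let $\bar A$ be $\eta^2$ times the padded matrix. Then $\|\bar A\|\le1$, and the same bound holds whenever $|A-\bar A|_\infty\le\eta^6$. Given $\varepsilon$, take the largest $\ell$ with $\eta^6=2^{-6C_0\ell^2}\ge\varepsilon$. Then $n\ge1/\varepsilon\ge\eta^{-6}$, $\log T\ge c\log(1/\varepsilon)$ and $s-1\ge c\log\log(1/\varepsilon)$. $\square$

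## 5. Applications

### 5.1 Gaussian noise of inverse polynomial size

**Corollary 9.** *Fix $a>0$ and let $\sigma=n^{-a}$. There are $c_a,C_a>0$ such that, as $n\to\infty$,*
$$\sup_{\|\bar A\|\le1}\mathbb P\big(\rho(\bar A+\sigma\Gamma)>n^{C_a\log\log n}\big)\to0,\qquad\sup_{\|\bar A\|\le1}\mathbb P\big(\rho(\bar A+\sigma\Gamma)\ge n^{c_a\log\log n}\big)\to1.$$

**Proof:** The first limit is Theorem 1 with $\alpha=1/n$. For the second, apply Theorem 2 with $\varepsilon=n^{-\min(a/2,1)}$, and use $\mathbb P(\sigma|\Gamma|_\infty>\varepsilon)\le2n^2\exp(-n^a/2)$. $\square$

In particular, no polynomial in $n$ and $1/\sigma$ bounds the smoothed growth factor with a fixed positive probability.

### 5.2 Other perturbations and pivoting rules

Theorem 2 is deterministic. It covers discrete noise, dependent noise, and rounding of the input to multiples of $\varepsilon$.

Every pivot in its proof lies in the first remaining column and is the largest entry of the whole residual. The proof therefore applies unchanged to partial pivoting, and to rook pivoting started from that column.

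## 6. Discussion

Inverse polynomial noise lowers the worst growth under complete pivoting from $n^{\Theta(\log n)}$ to $n^{\Theta(\log\log n)}$. With a fixed pivot order, the same noise gives polynomial growth. The superpolynomial growth that remains is thus a selection effect.

The results are asymptotic and concern exact arithmetic. We have not optimized the constants, and the construction only beats a polynomial in dimensions far beyond practical ones. It does not contradict the good behavior of complete pivoting in practice.

Several questions remain. The two bounds do not match when $\sigma=n^{-o(1)}$, or when $\sigma$ is superpolynomially small. The upper bound also does not cover rook pivoting. A rook search can be steered by rows that it never selects, so deleting those rows can change its outcome, and the proof of Lemma 3 breaks down.

## Appendix A. A note on raising the diagonal

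Here we prove Lemma 5. Define $\beta>0$ by $(1+\beta^2)^p=d$, so that $\beta^2\le2(\log d)/p$. Let $D$ be the $2p\times2p$ diagonal matrix with entries $d_j=(1+\beta^2)^{j-1}$ for $j\le p$ and $d_j=d$ for $j>p$. Let $S$ have independent random signs in the positions $(i,j)$ with $j\le p$ and $i>j$, and zeros elsewhere. Put
$$W=(I+\beta S)\,D\,(I-\beta S)^T.$$
This is an $LDV$ factorization, so the pivots are the $d_j$ and $W^{(p)}=dI_p$.

For $0\le t\le p$ and $i>t$, the diagonal entries of the residual telescope:
$$W^{(t)}_{ii}=d_i-\beta^2\sum_{t<j<i,\ j\le p}d_j=d_{t+1}.$$
An off-diagonal entry $W^{(t)}_{ik}$ is the sum of a term bounded by $\beta d\le1/2$ and
$$-\beta^2\sum_{t<j<\min(i,k),\ j\le p}d_jS_{ij}S_{kj}.$$
The products $S_{ij}S_{kj}$ are independent signs, and their coefficient vector has norm at most $2d(\log d)/\sqrt p$. Since $p\ge d^6$, Hoeffding's inequality bounds this sum by $1/2$, except with probability $2e^{-\sqrt p}$. There are $O(p^3)$ such entries. So with probability tending to one, $W$ is ordered and $|W|_\infty=1$.

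A $2p\times2p$ matrix with independent mean-zero entries bounded by $1$ has norm at most $C\sqrt p$ with probability at least $1-2e^{-p}$ (Vershynin, 2018, Theorem 4.4.5). On this event,
$$\|W\|\le d(1+C\beta\sqrt p)^2\le d^2.$$

Finally, let $x$ be column $k$ of $(I\pm\beta S)^{-1}$. Then $x_i=0$ for $i<k$ and $x_k=1$. For $i>k$ we have $x_i=\mp\beta\sum_{j<i}S_{ij}x_j$, and row $i$ of $S$ is independent of the earlier $x_j$. Therefore
$$\mathbb Ex_i^2=\beta^2\sum_{j<i,\ j\le p}\mathbb Ex_j^2\le\beta^2(1+\beta^2)^p\le1.$$
Each of the two inverses has expected squared Frobenius norm at most $4p^2$. By Markov's inequality, $\kappa(W)\le6p$ with probability at least $7/9$. For large $\ell$, some choice of signs has all the required properties. $\square$
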